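\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Dry Ten Martini Problem for Landau bands]{Dry Ten Martini Problem for the Landau Hamiltonian with a periodic potential}
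\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a weak periodic potential of Thouless--Kohmoto--Nightingale--den Nijs type splits a Landau level into a Cantor set with all gaps open. For anisotropic potentials this holds at every irrational flux. For the square-symmetric potential, which is critical, it holds whenever $\beta(\alpha)<\infty$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Motivations and Main Results}

We study the Landau Hamiltonian with a periodic potential,
\begin{equation}\label{landau}
H=(-i\nabla-\mathbf A)^2+\eta\cV \qquad\text{on } L^2(\R^2),
\end{equation}
where $\operatorname{curl}\mathbf A=B>0$ is constant, $\cV$ is real and $\Z^2$-periodic, and $\eta>0$ is the coupling. The number $\alpha=2\pi/B$ is the inverse of the flux per cell, and it is irrational throughout. Thouless, Kohmoto, Nightingale and den Nijs \cite{TKNN} explained the quantization of the Hall conductance with this operator and the potential
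\[
\cV_0=2v_1\cos2\pi x_1+2v_2\cos 2\pi x_2,\qquad v_1v_2\ne0 .
\]

For small $\eta$ the Landau level $B(2\ell+1)$ broadens into the $\ell$-th \emph{Landau band}. Gap labelling (see \cite{BES}) says that in a gap of this band the integrated density of states (IDS) equals
\begin{equation}\label{labels}
\sigma/\alpha+k,\qquad \sigma,k\in\Z,\quad \ell<\sigma+k\alpha<\ell+1,
\end{equation}
and $\sigma$ is the Hall conductance. The Dry Ten Martini Problem for $H$ asks whether every pair $(\sigma,k)$ in \eqref{labels} occurs.

To first order in $\eta$, the band is described by an almost Mathieu operator with coupling $|v_2/v_1|$, for which the answer is now known to be positive. This does not decide the problem for $H$. The neglected terms have infinite range in both lattice directions, and for any fixed $\eta$ they are larger than all but finitely many gaps.

Let $p_n/q_n$ be the convergents of $\alpha$ and $\beta(\alpha)=\limsup q_n^{-1}\ln q_{n+1}$. Put $\|\cV\|_R=\sum|\hat\cV_{mn}|e^{R(|m|+|n|)}$, and let $\mathcal L_\ell$ be the Laguerre polynomial. The first order term vanishes if $\mathcal L_\ell(\pi\alpha)=0$; this never happens for $\ell=0$.

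\begin{Theorem}\label{main}
Let $\alpha\notin\Q$ and $\mathcal L_\ell(\pi\alpha)\neq0$. Assume that $|v_1|\ne|v_2|$ or that $\beta(\alpha)<\infty$. There are $R,\varepsilon>0$ such that, if $\|\cV-\cV_0\|_R<\varepsilon$ and $0<\eta<\varepsilon$, every number \eqref{labels} is the value of the IDS on an open gap of $H$. In particular, the $\ell$-th Landau band is a Cantor set.
\end{Theorem}

This follows from a theorem on the rotation algebra $\cA_\alpha$, generated by unitaries with $UV=e^{2\pi i\alpha}VU$. Put
\[
H_\lambda=U+U^*+\lambda(V+V^*),\qquad
\Big\|\sum K_{mn}U^mV^n\Big\|_R=\sum|K_{mn}|e^{R(|m|+|n|)} .
\]
For an invertible self-adjoint $K$, let $N(K)$ be the trace of its negative spectral projection. The possible gap labels form the set $\Gamma=(\Z+\alpha\Z)\cap(0,1)$.

\begin{Theorem}\label{algebra}
Let $\alpha\notin\Q$ and $0<\lambda\le1$. Assume that $\lambda<1$ or that $\beta(\alpha)<\infty$. There are $R,\varepsilon>0$ with the following property. Let $K(E)$, $E\in[-5,5]$, be a $\|\cdot\|_R$-continuous family of self-adjoint elements with
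\[
\|K(E)-(H_\lambda-E)\|_R<\varepsilon .
\]
Then for every $\nu\in\Gamma$ there is $E$ such that $K(E)$ is invertible and $N(K(E))=\nu$.
\end{Theorem}

\begin{Corollary}\label{kicked}
For $\alpha,\lambda$ as in Theorem \ref{algebra} and small $\eta>0$, the kicked Harper operator $e^{-i\eta(U+U^*)}e^{-i\eta\lambda(V+V^*)}$ has all its gaps open.
\end{Corollary}

\begin{Remark}
In physical terms, every Hall conductance allowed by \eqref{labels} is realized in the continuum model. Our result has two limitations. The threshold $\varepsilon$ depends on $\alpha$. We also do not treat the case where $|v_1|=|v_2|$ and $\beta(\alpha)=\infty$; such $\alpha$ form a set of Hausdorff dimension zero.
\end{Remark}

\subsection{Previous progress}

For the almost Mathieu operator, Cantor spectrum was proved by Puig \cite{P} and Avila--Jitomirskaya \cite{AJ}. Avila--You--Zhou \cite{AYZ} opened all gaps for $\lambda\neq1$ and every irrational $\alpha$. Riedel \cite{Ri} proposed to reach $\lambda=1$ through the critical points of the Lyapunov exponent. The case $\lambda=1$ was recently settled by Borgnia--Faust \cite{BF} and by Avila--You--Zhou (see the account in \cite{GJY2}).

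Perturbations of the \emph{potential} are covered by the Type I theory of Ge--Jitomirskaya--You \cite{GJY1}. In that class, all gaps are open in the supercritical regime by Li--Xu--Zhou \cite{LXZ}, and in the subcritical regime by Ge \cite{Ge}. Han \cite{Han} treated next-nearest-neighbour hopping for Diophantine $\alpha$, away from self-duality.

For continuum magnetic operators, the reduction to a perturbed Harper operator is classical. Helffer--Sj\"ostrand \cite{HS} used it to obtain Cantor spectrum for special fluxes, whose partial quotients are all large. We know of no earlier proof that all gaps of a Landau band of \eqref{landau} are open, at any irrational flux.

\subsection{Novelty, ideas of the proof}

A preparation lemma (Section \ref{s3}) replaces $K(E)$ by an analytic $\SL(2,\R)$ cocycle close to the almost Mathieu cocycle. When $\lambda<1$, a further conjugacy brings us within reach of \cite{LXZ}. The main work concerns $\lambda=1$, where neither the cocycle nor its dual is almost reducible.

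Parts of our argument resemble two principles of \cite{AYZ}. The first is \emph{quantitative Aubry duality}: the Fourier coefficients of an analytic conjugacy solve a recursion of finite order, and their decay is incompatible with a degenerate gap. The second is the \emph{Moser--P\"oschel argument} \cite{MP}: a change of energy acts through a sum of squares of solutions, so it has a sign. Since no conjugacy to a constant is available, we work with the symmetric square of the cocycle.

In Section \ref{s4} we prove an exact normal form. Every cocycle near the almost Mathieu cocycle is analytically conjugate to the cocycle of a Harper operator with one small diagonal hopping term. So the infinitely many neglected terms amount to a single extra parameter. The proof combines a gluing in the spirit of Birkhoff's theory of $q$-difference equations \cite{Bi} with a duality argument for transversality.

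In Section \ref{s5} we show that gaps do not close in this finite dimensional family. We use a continuity method that starts from the theorem of \cite{AYZ}. As in \cite{Ri}, we follow the critical point of the Lyapunov exponent in the gap, and we work in the chiral gauge of \cite{JK}. At the critical point, the positive frequency part of the Green function solves the Moser--P\"oschel equation. The sign in that equation gives a normal family, and the dual recursion prevents its limit from degenerating.

\section{Preliminaries}\label{s2}

Write $z=e^{2\pi ix}$, $\omega=e^{2\pi i\alpha}$ and $\omega^{1/2}=e^{\pi i\alpha}$. For a function or a formal series $f$, put
\[
f^\pm(z)=f(\omega^{\pm1/2}z),\qquad f^{++}(z)=f(\omega z),\qquad f^{--}(z)=f(\omega^{-1}z).
\]
Let $\cW_r$ be the Banach algebra of scalar or matrix series $f=\sum f_jz^j$ with $\|f\|_r=\sum|f_j|e^{r|j|}<\infty$. We call $f$ real if it is real on $|z|=1$.

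\subsection{Gaps and cocycles}

The algebra $\cA_\alpha$ is simple and has a unique trace $\tr$. It acts faithfully on $\ell^2(\Z)$ by $(U\psi)_n=\psi_{n+1}$ and $(V\psi)_n=\omega^nz\,\psi_n$, for each $|z|=1$. The function $N$ is locally constant on invertible self-adjoint elements.

A self-adjoint $T$ has an \emph{open gap with label $\nu$} if $T-E$ is invertible and $N(T-E)=\nu$ for some $E$. This condition is open in $T$. The gap is then unique, and its midpoint $m_\nu(T)$ is continuous in $T$.

Let $J=c(V)U+U^*c(V)^*+d(V)$ with $d$ real and $a=|c|>0$. Then $J$ acts as a Jacobi matrix, with cocycle
\begin{equation}\label{coc}
A=\frac1a\begin{pmatrix}-d&-1\\a^2&0\end{pmatrix}.
\end{equation}
The element $J$ is invertible if and only if $(\alpha,A)$ is uniformly hyperbolic, and then $N(J)=1-2\rho(A)$, where $\rho$ is the fibered rotation number (see \cite{Ma}). Uniform hyperbolicity and $\rho$ are preserved by real conjugacies $A\mapsto X^{++}AX^{-1}$ with $X$ close to the identity. The cocycle of $H_\lambda-E$ is
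\[
S_{\lambda,E}=\begin{pmatrix}E-\lambda(z+z^{-1})&-1\\1&0\end{pmatrix}.
\]

\subsection{Harper operators with a diagonal hopping term}

Let $W=\omega^{1/2}VU$ and
\[
T_{\lambda,\tau}=U+U^*+\lambda(V+V^*)+\tau(W+W^*).
\]
This is a Jacobi matrix with $c=1+\tau\omega^{1/2}z$ and $d=\lambda(z+z^{-1})$. Its spectrum and IDS do not change under $\alpha\mapsto-\alpha$. Taking as generators $(U^*,W)$, $(V,U)$ and $(-U,-V)$ in turn, we see that
\begin{equation}\label{sym}
T_{\lambda,\tau},\qquad T_{\tau,\lambda},\qquad \lambda T_{1/\lambda,\tau/\lambda},\qquad -T_{\lambda,-\tau}
\end{equation}
have the same spectrum and the same IDS.

\subsection{Results that we use}

\begin{Theorem}[\cite{AYZ}]\label{ayz}
If $\alpha\notin\Q$ and $0<\lambda<1$, then $H_\lambda$ has an open gap with label $\nu$ for every $\nu\in\Gamma$.
\end{Theorem}

\begin{Theorem}[\cite{JM,BJ}]\label{zero}
Let $0<\lambda\le1$ and $0\le\tau\le1$. The Jacobi matrix with $c=1+\lambda\omega^{1/2}z$ and $d=\tau(z+z^{-1})$ has zero Lyapunov exponent on its spectrum.
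\end{Theorem}

For $\tau>0$ this is region II of the extended Harper model in \cite{JM}. For $\tau=0$ it follows from \cite{BJ}, \eqref{sym} and the Thouless formula.

\begin{Theorem}[\cite{LXZ}]\label{lxz}
Let $\alpha\notin\Q$. Suppose that an analytic quasiperiodic Schr\"odinger operator has positive Lyapunov exponent and acceleration one at every energy of its spectrum. Then it has an open gap with label $\nu$ for every $\nu\in\Gamma$.
\end{Theorem}

Theorem \ref{lxz} applies to $H_\lambda+f(V)$ when $\lambda>1$ and $f$ is real and small in $\cW_1$. Indeed, the Lyapunov exponent is continuous \cite{BJ}. The acceleration is an upper semicontinuous integer, and it is nonzero at spectral energies with positive exponent \cite{Av}.

\section{Reduction to Cocycles}\label{s3}

\begin{Lemma}\label{prep}
Given $\lambda,M,r>0$, there is $R$ with the following property. Let $|E|\le M$, and let $K=K^*$ be close to $H_\lambda-E$ in $\|\cdot\|_R$. Then there is a real $\SL(2)$-valued $A$, close to $S_{\lambda,E}$ in $\cW_r$, such that $K$ is invertible if and only if $(\alpha,A)$ is uniformly hyperbolic. In that case $N(K)=1-2\rho(A)$. The cocycle $A$ is continuous in $(K,E)$, and closeness is uniform in $E$.
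\end{Lemma}

\begin{proof}
We use the Banach algebra norm $\sum|K_{mn}|e^{R|m|+r|n|}$, with $R\ge r$. Call $m$ the degree of $U^mV^n$, and let $P$ be the projection onto degrees $\ge2$. Put $K_0=H_\lambda-E$ and consider
\[
(X,J')\longmapsto(1+X)^*(K_0+J')(1+X).
\]
Here $X$ has degrees $\geq1$, and $J'$ is self-adjoint with degrees in $\{-1,0,1\}$.

The differential at $0$ is $X^*K_0+K_0X+J'$, and $X^*K_0$ has degrees $\le0$. So the differential is an isomorphism onto the self-adjoint elements as soon as $X\mapsto PK_0X$ is an isomorphism onto the elements of degrees $\geq 2$. We have
\[
\|U^{-1}PK_0X-X\|\le e^{-R}(2\lambda e^r+M+1)\|X\|,
\]
so this is the case for large $R$.

By the inverse function theorem, $K=(1+X)^*J(1+X)$ with $X$ small and $J$ a Jacobi element. Its coefficients $c$ and $d$ are close in $\cW_r$ to $1$ and $\lambda(z+z^{-1})-E$. Hence $|c|$ extends to an element of $\cW_r$ close to $1$, and we take for $A$ the cocycle \eqref{coc}. Finally $K$ is invertible exactly when $J$ is, and then $N(K)=N(J)$, by moving $X$ to $0$.
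\end{proof}

The next lemma is used only when $\lambda\ne1$. Statements of this kind appear in \cite{AK}.

\begin{Lemma}\label{schr}
Let $|E|\le M$. Every real $\SL(2)$-valued $A$ close to $S=S_{\lambda,E}$ in $\cW_1$ is conjugate to $S-fe_{11}$, by a real matrix close to the identity. Here $f\in\cW_1$ is real, small, and continuous in $(A,E)$.
\end{Lemma}

\begin{proof}
Multiplied on the left by $S^{-1}$, the differential of $(Y,f)\mapsto e^{Y^{++}}(S-fe_{11})e^{-Y}$ at $0$ is
\[
(Y,f)\longmapsto \mathcal TY-Y+fe_{21},\qquad \mathcal TY=S^{-1}Y^{++}S .
\]
Its range contains $\mathcal T^j(fe_{21})$ for all $j\geq 0$ and all $f$. So it contains all multiples of the nilpotent matrices $\mathcal N_j=\mathcal T^je_{21}$.

The kernel $l_j$ of $\mathcal N_j(z)$ corresponds to the solutions that vanish at site $j$. Thus $l_j\neq l_{j+1}$, and $l_j=l_{j+2}$ only if $E-\lambda(z+z^{-1})$ vanishes at $\omega^{j+1}z$. This function has at most two zeros. So $l_0,\dots,l_4$ include three distinct lines, and $\mathcal N_0,\dots,\mathcal N_4$ span $\mathrm{sl}(2,\mathbb C)$ at every point of the annulus.

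By Wiener's lemma, the corresponding $3\times 3$ minors generate the unit ideal of $\cW_1$. Hence the differential has a bounded right inverse. We make it real by symmetrization, and continuous in $E$ by a partition of unity. The inverse function theorem finishes the proof.
\end{proof}

\section{Normal Form and Duality}\label{s4}

For $t=(E',\lambda',x_0,\tau)$, let $A_t(x)$ be the cocycle \eqref{coc} of $T_{\lambda',\tau}-E'$, evaluated at $x+x_0$. Thus $A_t=S_{\lambda,E}$ at $t_0=(E,\lambda,0,0)$.

\begin{Proposition}\label{nf}
Let $\beta(\alpha)<\infty$ and $0<\lambda\le1$. There is $r$ such that the following holds uniformly for $|E|\le5$. Every real $\SL(2)$-valued $A$ close to $S_{\lambda,E}$ in $\cW_{3r}$ is conjugate to some $A_t$, by a real analytic matrix close to the identity. The parameter $t$ is close to $t_0$ and is continuous in $(A,E)$.
\end{Proposition}

We fix $r$ large in terms of $\lambda$ and $\beta(\alpha)$, and write $S=S_{\lambda,E}$. Let $\cP$ be the set of real matrices $A_{-1}z^{-1}+A_0+A_1z$ with determinant $1$. The proof rests on two lemmas.

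\begin{Lemma}\label{glue}
For $A$ as in Proposition \ref{nf}, there is a real $X=X(A)\in\cW_{2r}$ with constant determinant such that
\[
\cB(A):=X^{++}AX^{-1}\in\cP .
\]
The map $(A,E)\mapsto X$ is smooth, and $X(S)=\mathrm{id}$.
\end{Lemma}

\begin{proof}
On the annulus $e^{-3r}\le|z|\le e^{-r}$, the entry $a_{11}$ of $A$ is large and $-za_{11}/\lambda$ is close to $1$. The other entries are bounded by $2$. By contraction, the equations
\[
u^{++}=\frac{a_{21}+a_{22}u}{a_{11}+a_{12}u},\qquad
s=\frac{a_{22}s^{++}-a_{12}}{a_{11}-a_{21}s^{++}}
\]
have unique small holomorphic solutions there. Let $C$ have columns $(1,u)^T$ and $(s,1)^T/(1-us)$. Then $\det C=1$ and
\[
AC=C^{++}\diag(\mu,\mu^{-1}),\qquad \mu=a_{11}+a_{12}u=-\lambda z^{-1}e^f,
\]
with $f$ holomorphic and small.

Let $\gamma$ be the circle $|z|=e^{-2r}$. The Fourier coefficients of $f$ on $\gamma$ are $O(e^{-r|j|})$, and $r>\beta(\alpha)+2$. So the equation $\varphi^{++}-\varphi=f-f_0$ has a solution of mean zero in the Wiener algebra of $\gamma$, and $f\mapsto\varphi$ is bounded. This is the only use of $\beta(\alpha)<\infty$. With $C_A=C\diag(e^\varphi,e^{-\varphi})$ we obtain, on $\gamma$,
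\[
A=C_A^{++}D_AC_A^{-1},\qquad D_A=\diag\big(-\lambda e^{f_0}z^{-1},\,-\lambda^{-1}e^{-f_0}z\big).
\]

When $A=S$, the functions $u,s,f,\varphi$ extend holomorphically to the inside of $\gamma$, and so does $C_S$. Hence $A'=C_S^{++}D_AC_S^{-1}$ is holomorphic inside $\gamma$, except for a simple pole at $0$. The matrix $F=C_AC_S^{-1}$ is close to the identity, has determinant $1$, and satisfies $A=F^{++}A'F^{-1}$ on $\gamma$.

Let $F^\sharp(z)=\overline{F(1/\bar z)}$, with entrywise conjugation. Let $P_\pm$ project on the strictly positive and strictly negative powers of $z$. The equation
\[
X=\mathrm{id}-P_-\big(X(F-\mathrm{id})\big)-P_+\big(X(F^\sharp-\mathrm{id})\big)
\]
is a contraction in $\cW_{2r}$. By uniqueness, its solution is real.

The equation says that $XF$ extends holomorphically to the inside of $\gamma$, and that $XF^\sharp$ extends to the outside of the reflected circle. Therefore $\det X$ extends to the Riemann sphere and is constant. On $\gamma$ we have
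\[
X^{++}AX^{-1}=(XF)^{++}A'(XF)^{-1}.
\]
So $\cB(A)$ extends to the inside of $\gamma$, with at most a simple pole at $0$. Since it is real, the same holds at $\infty$. Thus $\cB(A)\in\cP$. Each step is smooth in $(A,E)$, and $F=\mathrm{id}$ when $A=S$.
\end{proof}

The second lemma resembles an infinitesimal form of quantitative Aubry duality.

\begin{Lemma}\label{dual}
Let $f$ lie in the span of $1$, $\cos2\pi x$, $\sin2\pi x$ and $\cos4\pi x$. If a traceless $Y\in\cW_{2r}$ satisfies $Y^{++}S-SY=fe_{11}$, then $f=0$ and $Y=0$.
\end{Lemma}

\begin{proof}
Put $g=Y_{21}^{++}$, $b=Y_{11}^+$ and $w=E-\lambda(z+z^{-1})$. The equation is equivalent to $Y_{12}=-g$ and
\[
b^++b^-=wg,\qquad w(b^+-b^-)-g^{++}+g^{--}=f .
\]
With $c_j=2i\sin(\pi j\alpha)b_j$, the dual equations are
\begin{align}
2\cos(\pi j\alpha)\,b_j&=Eg_j-\lambda(g_{j-1}+g_{j+1}),\label{d1}\\
f_j&=Ec_j-\lambda(c_{j-1}+c_{j+1})-2i\sin(2\pi j\alpha)\,g_j.\label{d2}
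\end{align}
Let $Z_j=(g_j,g_{j+1},c_j,c_{j+1})$. For $j\ge3$ we have $f_j=0$, and so
\[
|Z_{j-1}|\le C\lambda^{-1}|\sin\pi j\alpha|^{-1}|Z_j|,
\]
where $C$ denotes absolute constants.

For $0<j<q_n$ one has $\|j\alpha\|_{\R/\Z}\ge\frac12\|jp_n/q_n\|_{\R/\Z}$. By Stirling's formula, $\prod_{0<j<q_n}|\sin\pi j\alpha|\ge C^{-q_n}$. Since $Y\in\cW_{2r}$, it follows that
\[
|Z_2|\le C\|Y\|_{2r}\,(C\lambda^{-1}e^{-2r})^{q_n-1}\longrightarrow0
\]
for our choice of $r$. Hence $g_j=b_j=0$ for $j\ge2$, and in the same way for $j\le-2$.

Now \eqref{d1} at $j=\pm2$ gives $g_{\pm1}=0$. At $j=\pm1$ it gives $2\cos(\pi\alpha)b_{\pm1}=-\lambda g_0$, so $c_1=-c_{-1}$. Equation \eqref{d2} at $j=\pm2$ gives $-\lambda c_{\pm1}=f_{\pm2}$. Since $f_2=f_{-2}$, we get $c_{\pm1}=0$. Then $b_{\pm1}=g_0=0$, and $b_0=0$ by \eqref{d1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nf}]
The real matrices $A_{-1}z^{-1}+A_0+A_1z$ form a space of dimension $12$. The determinant maps it to the real trigonometric polynomials of degree at most $2$. Its differential at $S$ is
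\[
\delta\mapsto w\delta_{22}+\delta_{21}-\delta_{12},\qquad w=E-\lambda(z+z^{-1}),
\]
which is onto. So $\cP$ is a manifold of dimension $7$ near $S$. Consider
\[
\Xi:(t,G)\longmapsto G\,\cB(A_t)\,G^{-1}\in\cP,\qquad (t,G)\in\R^4\times\SL(2,\R).
\]
We claim that $d\Xi$ is injective at $(t_0,\mathrm{id})$.

Call $Y^{++}S-SY$ a coboundary if $Y\in\cW_{2r}$ is traceless. By Lemma \ref{glue}, $d\Xi(\dot t,\dot G)$ is the derivative of $A_t$ along $\dot t$ plus a coboundary. The derivatives of $A_t$ in $E'$, $\lambda'$ and $x_0$ are $e_{11}$ times $1$, $-2\cos2\pi x$ and $4\pi\lambda\sin2\pi x$. With $\chi=\cos2\pi(x+\alpha/2)$, the derivative in $\tau$ is
\[
\begin{pmatrix}-\chi w&\chi\\ \chi&0\end{pmatrix}.
\]
Let $y=\cos(2\pi x)/(2\cos\pi\alpha)$, so that $y+y^{++}=\chi$. Adding the coboundary of $\diag(y,-y)$ turns this derivative into $-2yw\,e_{11}$. The function $yw$ is an even trigonometric polynomial of degree exactly $2$.

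Hence, modulo coboundaries, $d\Xi(\dot t,\dot G)=fe_{11}$, where $\dot t\mapsto f$ is a bijection onto the space in Lemma \ref{dual}. If $d\Xi(\dot t,\dot G)=0$, that lemma gives $\dot t=0$. Then the coboundary of $\dot G$ vanishes, and the lemma gives $\dot G=0$. This proves the claim.

So $\Xi$ is a local diffeomorphism, uniformly in $E$. For $A$ close to $S$ we can therefore solve $\cB(A)=G\,\cB(A_t)\,G^{-1}$, with $(t,G)$ continuous in $(A,E)$. The conjugacy from $A$ to $A_t$ is $X(A_t)^{-1}G^{-1}X(A)$.
\end{proof}

\section{A Moser--P\"oschel Argument without Reducibility}\label{s5}

\begin{Proposition}\label{open}
Let $\alpha\notin\Q$, $\lambda>0$ and $|\tau|<\min(1,\lambda)/20$. Then $T_{\lambda,\tau}$ has an open gap with label $\nu$ for every $\nu\in\Gamma$.
\end{Proposition}

The case $(\lambda,\tau)=(1,0)$ is the known critical theorem \cite{BF}; the proof below does not use it.

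By \eqref{sym} we may assume $0<\lambda\le1$ and $0\le\tau<\lambda/20$, and we may replace $T_{\lambda,\tau}$ by $T_{\tau,\lambda}$. Put
\[
\Lambda(z)=(1+\lambda z)(1+\lambda z^{-1}),\qquad w(z)=E-\tau(z+z^{-1}).
\]
After a diagonal gauge transformation, the eigenvalue equation becomes
\begin{equation}\label{eig}
a_n\psi_{n+1}+a_{n-1}\psi_{n-1}=w(\omega^nz)\psi_n,\qquad a_n=\Lambda^+(\omega^nz)^{1/2}.
\end{equation}
We denote the Jacobi matrix by $J$ and its Lyapunov exponent by $L(E)$. All energies below satisfy $|E|\le4.1$.

\subsection{The Moser--P\"oschel equation}

For a constant $\kappa$, consider the system
\begin{equation}\label{sys}
b^++b^-=wg,\qquad \Lambda^+g^{++}-\Lambda^-g^{--}=w(b^+-b^-)+\kappa .
\end{equation}
To a pair $(g,b)$ we attach the quadratic forms
\[
Q(z)(u,y)=\Lambda^+g^{++}u^2-2b^+uy+gy^2 .
\]
For a solution $\psi$ of \eqref{eig}, put $Q_n(\psi)=Q(\omega^nz)(\psi_n,a_n\psi_{n+1})$. If $(g,b)$ solves \eqref{sys}, then
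\begin{equation}\label{MP}
Q_n(\psi)-Q_{n-1}(\psi)=\kappa\,\psi_n^2 .
\end{equation}
To check this, let $u=\psi_n$, $y=a_n\psi_{n+1}$ and $y'=a_{n-1}\psi_{n-1}$, so that $y+y'=wu$. Then $Q_{n-1}(\psi)=\Lambda^-g^{--}u^2-2b^-uy'+gy'^2$, with all functions evaluated at $\omega^nz$. By \eqref{sys}, the difference is
\[
\kappa u^2+u\big[(y+y')(b^+-b^-)+(b^++b^-)(y-y')-2b^+y+2b^-y'\big],
\]
and the bracket vanishes.

\begin{Lemma}\label{meas}
If \eqref{sys} has a real measurable solution almost everywhere on $|z|=1$, with $\kappa\ne0$, then $E$ is not in the spectrum.
\end{Lemma}

\begin{proof}
We may assume $\kappa>0$. Let $\Sigma_n(\psi)=\sum_{j=1}^n\psi_j^2$, so that $Q_n=Q_0+\kappa\Sigma_n$. The transfer matrices acting on $(\psi_n,a_n\psi_{n+1})$ have determinant $1$. Therefore
\[
\det(Q_0+\kappa\Sigma_n)=\det Q(\omega^nz).
\]
By Poincar\'e recurrence, for almost every $z$ the right side is bounded along a subsequence. So the smaller eigenvalue of the increasing sequence $\Sigma_n$ stays bounded. Hence \eqref{eig} has a nonzero solution in $\ell^2(\Z_+)$.

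This solution is unique up to a scalar, since the Wronskian is constant. It defines a measurable invariant line field. The logarithm $\phi$ of the expansion along this field is integrable, because $\ln a_0$ is. The Birkhoff sums of $\phi$ tend to $-\infty$ almost everywhere. By Atkinson's theorem \cite{At}, the Birkhoff sums of an integrable function of mean zero are recurrent, so $\int\phi<0$. Thus $L(E)>0$, and Theorem \ref{zero} applies.
\end{proof}

\subsection{The dual recursion}

A \emph{formal solution} is a nonzero pair of power series $(g,b)$ with real coefficients and $g(0)=0$, which solves \eqref{sys} with $\kappa$ replaced by $i\kappa$. The constant terms of \eqref{sys} give
\begin{equation}\label{kappa}
b_0=-\tau g_1/2,\qquad \kappa=2\sin(\pi\alpha)(\lambda g_1+\tau b_1).
\end{equation}
For $j\ge1$, the coefficients of $z^j$ give
\begin{equation}\label{rec}
\begin{aligned}
&2\cos(\pi j\alpha)\,b_j=Eg_j-\tau(g_{j-1}+g_{j+1}),\\
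&\lambda\sin((2j+1)\pi\alpha)\,g_{j+1}+\tau\sin((j+1)\pi\alpha)\,b_{j+1}=\ell_j ,
\end{aligned}
\end{equation}
where $\ell_j$ is linear in the $g_i,b_i$ with $i\le j$, and polynomial in $E,\lambda,\tau$.

If $\tau>0$, all coefficients are therefore determined by $(g_1,b_1)$, continuously in $(E,\lambda,\tau)$. If $\tau=0$, they are determined by $g_1$, continuously in $(E,\lambda)$. In both cases $(g_1,b_1)\neq(0,0)$. Also $g\ne0$, since $b^++b^-=0$ forces $b=0$.

Put $m=b^+/g$. If $b\ne0$, the first equation of \eqref{sys} gives
\begin{equation}\label{ratio}
\frac{b^-}{g}=w-m,\qquad \frac{g^{++}}g=\frac{m}{(w-m)^{++}},\qquad \frac{g^{--}}g=\frac{w-m}{m^{--}} .
\end{equation}

\begin{Lemma}\label{rigid}
Let $(g,b)$ be a formal solution. If $m$ is the Laurent series at $0$ of a meromorphic function in the unit disc $\D$, then $\kappa\ne0$.
\end{Lemma}

\begin{proof}
For $\tau=0$ this follows from \eqref{kappa}. Let $\tau>0$ and suppose that $\kappa=0$. Then $g_1\ne0$, $b_0\ne0$ and $b_1/g_1=-\lambda/\tau$. By \eqref{sys}, the series $(b^+)^2-\Lambda^+gg^{++}$ is invariant under $z\mapsto\omega z$. So it equals its constant term:
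\begin{equation}\label{inv}
(b^+)^2-\Lambda^+gg^{++}=b_0^2 .
\end{equation}

Dividing by $g^2$ and using \eqref{ratio}, we see that $g^2$ and $g^{++}/g$ are meromorphic in $\D$. The points where $g^2$ has odd order thus form a discrete set that is invariant under $z\mapsto\omega z$. This set does not contain $0$, so it is empty. Hence $g$ is meromorphic in $\D$, and so is
\[
h=(b^+-b_0)/g,\qquad |h(0)|=\lambda/\tau>20 .
\]
By \eqref{inv} and \eqref{sys},
\begin{equation}\label{ric}
h+\Lambda^-/h^{--}=w .
\end{equation}

The function $\Lambda$ has no zero in $0<|z|<\lambda$. In that region, \eqref{ric} shows that $h$ has a pole at $z$ exactly when it has a zero of the same order at $\omega^{-1}z$. By Jensen's formula, the mean of $\ln|h|$ over $|z|=\lambda/2$ equals $\ln|h(0)|$. So for almost every $z$ on this circle, $y_n=\prod_{0\le j<n}h(\omega^jz)$ satisfies $|y_n|^{1/n}\to\lambda/\tau>20$.

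On the other hand, \eqref{ric} gives $y_{n+1}=w(\omega^nz)y_n-\Lambda^-(\omega^nz)y_{n-1}$. On this circle $|w|+|\Lambda^-|\le10$, so $|y_n|=O(10^n)$. This is a contradiction.
\end{proof}

\subsection{Inside an open gap}

Suppose now that $\lambda<1$ and that the gap with label $\nu$ is open. By the Thouless formula and Theorem \ref{zero}, $L$ is strictly concave in the gap and tends to $0$ at both ends. Let $E$ be its unique critical point there, that is, the unique zero of $\tr(J-E)^{-1}$.

Write $(J-E)^{-1}(k,n)=\psi^{l}_k\psi^{r}_n$ for $k\le n$, where $\psi^{l}$ decays at $-\infty$ and $\psi^{r}$ decays at $+\infty$. Define
\[
\fg=\psi^{l}_0\psi^{r}_0,\qquad
\fb^+=\tfrac12a_0(\psi^{l}_0\psi^{r}_1+\psi^{l}_1\psi^{r}_0)=a_0(J-E)^{-1}(0,1)-\tfrac12 .
\]
These functions are real analytic in $x$. They are even, by the reflection $n\mapsto-n$, so their Fourier coefficients are real. By \eqref{eig} they solve \eqref{sys} with $\kappa=0$. The associated form is
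\begin{equation}\label{null}
(y\psi_0^{l}-ua_0\psi_1^{l})(y\psi_0^{r}-ua_0\psi_1^{r}).
\end{equation}
Its null lines are the two distinct lines spanned by $\psi^{l}$ and $\psi^{r}$. Our choice of $E$ means that the mean $\fg_0$ vanishes. Put
\[
g=\sum_{j\ge1}\fg_jz^j,\qquad b=\tfrac12\fb_0+\sum_{j\ge1}\fb_jz^j .
\]

\begin{Lemma}\label{HB}
The pair $(g,b)$ is a formal solution, holomorphic near $\overline\D$. On $|z|=1$, the function $g$ has no zero and $m=b^+/g$ takes no real value.
\end{Lemma}

\begin{proof}
Since $\fg_0=0$, the coefficients of positive powers of $z$ in \eqref{sys} are the same for $(g,b)$ as for $(\fg,\fb)$. No negative powers appear. The constant term of the first equation for $(\fg,\fb)$ reads $\fb_0=-\tau\fg_1$, and this is also the constant term of that equation for $(g,b)$. The constant term of the second equation defines $i\kappa$, as in \eqref{kappa}. So $(g,b)$ is a formal solution, and $\kappa\ne0$ by Lemma \ref{rigid}.

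Fix $|z|=1$, and let $Q$ be the complex form attached to $(g,b)$. Its real part is one half of \eqref{null}. Its imaginary part comes from a bounded real solution of \eqref{sys} with constant $\kappa$. Summing \eqref{MP}, we get
\[
\operatorname{Im}Q_0(\psi^{r})=-\kappa\sum_{n\ge1}(\psi^{r}_n)^2,\qquad
\operatorname{Im}Q_0(\psi^{l})=\kappa\sum_{n\le0}(\psi^{l}_n)^2 .
\]
So in real coordinates $(\xi,\zeta)$ along the two null lines,
\[
Q=c_0\xi\zeta+i(c_1\xi^2+c_2\xi\zeta-c_3\zeta^2),\qquad c_j\in\R,\quad c_0\ne0,\quad c_1c_3>0 .
\]
This form vanishes at no nonzero real vector. In particular $g=Q(0,1)\ne0$.

The two roots $\xi/\zeta$ of $Q$ are not real, and their product $-c_3/c_1$ is negative. So they lie in the same open half-plane. This property is invariant under real changes of coordinates. It therefore holds for the two roots $y/u$, whose average is $m$.
\end{proof}

\subsection{Proof of Proposition \ref{open}}

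Fix $\nu\in\Gamma$. By Theorem \ref{ayz}, the gap with label $\nu$ is open at $(1/2,\tau_0)$ for all small $\tau_0\geq 0$. Take $\tau_0=0$ if $\tau=0$, and $\tau_0>0$ otherwise. Join $(1/2,\tau_0)$ to $(\lambda,\tau)$ by a segment $(\lambda_s,\tau_s)$, $0\le s\le1$. Then $\lambda_s<1$ for $s<1$, and $\tau_s$ vanishes either always or never.

Suppose that the gap is not open for some $s$, and let $s_*>0$ be the first such value. For $s<s_*$, Lemma \ref{HB} provides $E_s$ and $(g_s,b_s)$, continuous in $s$. So the number $d$ of zeros of $g_s$ in $\D$ does not depend on $s$. Neither does the sign of $\operatorname{Im}m_s$ on the circle. We take it to be positive; otherwise replace $i$ by $-i$ below.

Rescale $(g_s,b_s)$ so that $|g_1|+|b_1|=1$, and let $s\uparrow s_*$ along a sequence. By \eqref{rec}, we may assume that $E_s\to E$ and that $(g_s,b_s)$ converges coefficientwise to a formal solution $(g,b)$ at $(E,\lambda_{s_*},\tau_{s_*})$.

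We note that $b\ne0$. Otherwise $wg=0$, so $\tau_{s_*}=E=0$. But the IDS is jointly continuous, and for $\tau=0$ it equals $1/2\notin\Gamma$ at $E=0$.

We now show that $m=b^+/g$ is of bounded type, that is, a quotient of bounded holomorphic functions in $\D$. On the circle we have $|b_s^+-ig_s|<|b_s^++ig_s|$, and $m_s+i$ has winding number zero. So $b_s^++ig_s$ has exactly $d$ zeros in $\D$. Let $\Theta_s$ be the Blaschke product with these zeros. By the maximum principle,
\[
\Theta_s\,(b_s^+-ig_s)=\Phi_s\,(b_s^++ig_s),
\]
where $\Phi_s$ is holomorphic in $\D$ and $|\Phi_s|\le1$.

Along a further subsequence, $\Phi_s\to\Phi$ and $\Theta_s\to\Theta$ locally uniformly. Because $d$ is fixed, $\Theta$ is a finite Blaschke product or a unimodular constant. In particular $\Theta\ne0$. Passing to the limit in each Taylor coefficient, we get
\[
(\Theta-\Phi)\,b^+=i(\Theta+\Phi)\,g .
\]
Since $g\ne0$ and $\Theta\neq0$, we have $\Theta\ne\Phi$. Hence $m=i(\Theta+\Phi)/(\Theta-\Phi)$ is of bounded type.

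By Lemma \ref{rigid}, $\kappa\ne0$. Dividing the second equation of \eqref{sys} by $g$ and using \eqref{ratio}, we find
\[
\frac{i\kappa}{g}=\Lambda^+\frac{m}{(w-m)^{++}}-\Lambda^-\frac{w-m}{m^{--}}-w(2m-w).
\]
So $g$ and $b$ are of bounded type as well, and they have radial limits almost everywhere. The imaginary parts of these limits form a real measurable solution of \eqref{sys} with constant $\kappa\ne0$.

By Lemma \ref{meas}, $E$ is not in the spectrum at $s_*$. Since $N$ is locally constant, the gap containing $E$ has label $\nu$. This contradicts the choice of $s_*$. \qed

\section{Proof of the Main Results}

\begin{proof}[Proof of Theorem \ref{algebra}]
Fix $\nu\in\Gamma$. The constants $R$ and $\varepsilon$ below do not depend on $\nu$.

Assume first that $\beta(\alpha)<\infty$. Lemma \ref{prep} and Proposition \ref{nf} give continuous functions $E'(E)$, $\lambda'(E)$, $\tau(E)$, close to $E$, $\lambda$, $0$. They are such that $K(E)$ is invertible if and only if $T_{\lambda',\tau}-E'$ is, and then the two values of $N$ agree. For small $\varepsilon$, Proposition \ref{open} applies to every $T_{\lambda'(E),\tau(E)}$. So the function
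\[
E\longmapsto E'(E)-m_\nu\big(T_{\lambda'(E),\tau(E)}\big)
\]
is defined and continuous. It is negative at $-5$ and positive at $5$. At a zero of this function, $K(E)$ is invertible and $N(K(E))=\nu$.

Now let $\lambda<1$ and let $\alpha$ be any irrational. Exchange $U$ and $V$, which replaces $\alpha$ by $-\alpha$. Then $K(E)/\lambda$ is close to $H_{1/\lambda}-E/\lambda$. By Lemmas \ref{prep} and \ref{schr}, $K(E)$ is invertible if and only if
\[
H_{1/\lambda}+f_E(V)-E/\lambda
\]
is, with the same value of $N$. Here $f_E\in\cW_1$ is small, real and continuous in $E$. By Theorem \ref{lxz}, the function $E/\lambda-m_\nu(H_{1/\lambda}+f_E(V))$ is defined and continuous. It changes sign on $[-5,5]$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the standard splitting into cyclotron and guiding center variables; see \cite{BES} for the trace per unit area. With a suitable orientation, $L^2(\R^2)=L^2(\R)\otimes L^2(\R)$ and
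\[
(-i\nabla-\mathbf A)^2=h\otimes1,\qquad e^{2\pi ix_1}=D_1\otimes U,\qquad e^{2\pi ix_2}=D_2\otimes V .
\]
Here $h$ has simple eigenvalues $B(2j+1)$, $j\ge0$. The $D_i$ are unitary, and their $\ell$-th diagonal matrix element is
\[
\delta=e^{-\pi\alpha/2}\mathcal L_\ell(\pi\alpha)\ne0 .
\]
The trace per unit area is $\alpha^{-1}\operatorname{Tr}\otimes\tr$. Exchanging the axes if necessary, we assume $\lambda=|v_2/v_1|\le1$.

Let $e=B(2\ell+1)+\eta|v_1\delta|E$ with $|E|\le5$. Let $\Pi$ be the projection on the $\ell$-th Landau level, and $\Pi'=1-\Pi$. For small $\eta$, the operator $\mathcal S=\Pi'(H-e)\Pi'$ is invertible on the range of $\Pi'$. Its Neumann series converges in the Banach algebra of sums $\sum T_{mn}\otimes U^mV^n$ with norm $\sum\|T_{mn}\|e^{R(|m|+|n|)}$. So the Schur complement
\[
\mathcal F(E)=\Pi(H-e)\Pi-\eta^2\,\Pi\cV\,\Pi'\mathcal S^{-1}\Pi'\,\cV\Pi
\]
belongs to $\cA_\alpha$ and is $\|\cdot\|_R$-continuous in $E$. After changing the signs of $U$ and $V$ if necessary, $K(E)=\mathcal F(E)/(\eta|v_1\delta|)$ satisfies
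\[
\|K(E)-(H_\lambda-E)\|_R=O\big(\eta+\|\cV-\cV_0\|_R\big).
\]

Given $(\sigma,k)$ as in \eqref{labels}, let $\nu=\sigma+k\alpha-\ell\in\Gamma$. Theorem \ref{algebra} gives $E$ with $\mathcal F(E)$ invertible and $N(\mathcal F(E))=\nu$. We have
\[
H-e=(1+\mathcal G)^*(\mathcal F\oplus\mathcal S)(1+\mathcal G),\qquad \mathcal G=\eta\,\mathcal S^{-1}\Pi'\cV\Pi ,
\]
so $e$ lies in a gap of $H$. Move $\mathcal G$ to $0$, and then move the coupling inside $\mathcal S$ to $0$. The operator stays invertible, so the trace of its negative spectral projection does not change. Hence the IDS at $e$ is $(\ell+\nu)/\alpha=\sigma/\alpha+k$.

These values are dense in $(\ell/\alpha,(\ell+1)/\alpha)$. The IDS is monotone and its points of increase form the spectrum. It follows that the band contains no interval and no isolated point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kicked}]
For small $\eta$, the logarithmic series converges in $\|\cdot\|_R$. It writes the operator as $e^{-i\eta\tilde H}$, with $\tilde H$ self-adjoint and $\|\tilde H-H_\lambda\|_R=O(\eta)$. Apply Theorem \ref{algebra} to $K(E)=\tilde H-E$.
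\end{proof}

\end{document}
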